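\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Main Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calM}{\mathcal M}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\title{The number of relative equilibria in the PCR4PB\\ with a homogeneous potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the relative equilibria of the planar, circular, restricted 4-body problem with equilateral primaries, for all positive masses and every potential $r^{-\alpha}/\alpha$ with $\alpha>-2$. The number is 8, 9 or 10, with a single exception: at one exponent $\alpha_*\approx-1.652$, equal masses give 7. We also describe the bifurcation set. The proof uses no computer, even in the Newtonian case.
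\end{abstract}

\setlength{\parindent}{0cm}
\setlength{\parskip}{1.5ex}

\section{Introduction}

Three Newtonian bodies have five classes of relative equilibria, found by Euler and Lagrange. For four bodies the exact number is unknown. Hampton and Moeckel \cite{HM} proved that it lies between 32 and 8472, and the computations of Sim\'o \cite{Simo} suggest that it never exceeds 50. Recently Tomar \cite{Tomar} counted the convex configurations.

More is known for the restricted problem, in which a weightless body moves in the field of a Lagrange triangle. It was explored by Pedersen \cite{Ped}, Sim\'o \cite{Simo}, Gannaway \cite{Gan} and Arenstorf \cite{Are}. Leandro \cite{Lea} proved that exactly six relative equilibria lie outside the triangle, and Kulevich, Roberts and Smith \cite{KRS} bounded the total by 196. Barros and Leandro \cite{BL11,BL14} described the bifurcation set and proved that the total is 8, 9 or 10. Their proof rests on exact computations with large polynomials. Figueras, Tucker and Zgliczy\'nski \cite{FTZ} proved the same count by interval arithmetic, and suggested other force laws as a further application.

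All these results concern the Newtonian exponent $\alpha=1$. The case for letting the exponent vary is made by Hampton \cite{Ham}. For the logarithmic potential $\alpha=0$, which describes point vortices, the upper bound 10 is a special case of a theorem of Khavinson and Neumann \cite{KN}. We know of no count valid for all masses at any other exponent.

In this paper we give the exact count for every real $\alpha>-2$ and all positive masses (Theorem~\ref{thm:main}). The Newtonian picture persists at all exponents but one: a simple closed curve in the mass space separates ten relative equilibria from eight. At the remaining exponent the curve collapses to a point, where there are only seven. The bound on $\alpha$ is natural, since at $\alpha=-2$ every point is a relative equilibrium.

Our starting point, which expresses the masses in terms of the position, goes back to Dziobek \cite{Dzi} and Pedersen. Degree arguments in the seven admissible regions appear in \cite{GPRU}. The passage from non-degeneracy to uniqueness by a covering argument is well known, see \cite{Tomar}, where a 4-body version of formula \eqref{eq:H} is also given. Comparing two masses through convexity is in the spirit of Albouy, Fu and Sun \cite{AFS}. The new ingredients are estimates of the Hessian that hold for all exponents, and a sign rule for the quadratic bifurcations.

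Appendix~\ref{app} contains a companion result for primaries at rest in an arbitrary triangle: they have at most four equilibria, as conjectured by Maxwell.

\section{Formulating the problem}

Let the primaries $p_1,p_2,p_3\in\R^2$ span an equilateral triangle with unit sides. Let their masses $m_i>0$ have sum one, and let $c$ be their center of mass. Write $r_i=\|z-p_i\|$ and $s_i=r_i^2$. The amended potential is
\[
V(z;m)=\frac12\|z-c\|^2+\sum_{i=1}^3m_i\frac{r_i^{-\alpha}}{\alpha},
\]
where $r^{-\alpha}/\alpha$ means $-\log r$ if $\alpha=0$. The relative equilibria are the critical points of $V$ in $\R^2\setminus\{p_1,p_2,p_3\}$. Throughout, $b=1+\alpha/2>0$, and
\[
g(s)=\frac{s^{-b}-1}{b},\qquad \ell(s)=\frac{1-s^b}{b},\qquad \rho(s)=s\ell(s)=-\frac{g(s)}{g'(s)} .
\]
These functions have the sign of $1-s$. We write $g_i,\ell_i,\rho_i$ for their values at $s_i$. Then
\begin{equation}\label{eq:grad}
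\nabla V=-b\sum m_ig_i\,(z-p_i).
\end{equation}

\begin{problem}
Determine the number of zeros of \eqref{eq:grad} as a function of $m$ and $\alpha$.
\end{problem}

\subsection{The mass space}

Let $\calS$ be the open simplex of normalized masses, and $\calM\subset\calS$ the part where $m_1\le m_2\le m_3$. By symmetry it is enough to state the count on $\calM$. There we use the coordinates $m_1/m_2\in(0,1]$ and $m_3/m_2\in[1,\infty)$.

\subsection{The configuration space}

Write $z=\sum\lambda_ip_i$ with $\sum\lambda_i=1$, and set
\[
P=\lambda_1\lambda_2+\lambda_2\lambda_3+\lambda_3\lambda_1,\qquad \Pi=\lambda_1\lambda_2\lambda_3,\qquad t=1-P\ge\tfrac23,\qquad \tau_i=1-s_i .
\]
For $\{i,j,k\}=\{1,2,3\}$, direct expansion gives
\begin{gather}
s_i=\lambda_j^2+\lambda_j\lambda_k+\lambda_k^2=t-\lambda_i,\qquad \tau_i=\lambda_i+P,\qquad s_j+s_k-1=\lambda_i-2P,\label{eq:bary}\\
\sum\lambda_i\tau_i=t,\qquad \sum_{i<j}\tau_i\tau_j=3P(1+P),\qquad \tau_1\tau_2\tau_3=\Pi+2P^2+P^3.\label{eq:sym}
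\end{gather}
Let $\calC$ be the set where $\lambda_i\tau_i>0$ for all $i$. We have $P\ge0$ on the closed triangle, while $P=\lambda_j+\lambda_k-s_i<0$ if $\lambda_j,\lambda_k\le0$ and $z\ne p_i$. It follows that $\calC$ is the disjoint union of seven connected open sets:
\begin{itemize}
\item the open triangle $\calT$;
\item the circular sectors $\calA_i=\{\lambda_j,\lambda_k<0,\ s_i<1\}$;
\item the curvilinear triangles $\calB_i=\{s_j,s_k<1<s_i\}$, on which $\lambda_i<0<\lambda_j,\lambda_k$.
\end{itemize}
On $\calC$ define $M_i=\lambda_i/g_i>0$.

\begin{lemma}\label{lem:basic}
A point $z$ is a relative equilibrium for $m$ if and only if $z\in\calC$ and $m$ is proportional to $(M_1,M_2,M_3)$. As $m$ ranges over a compact subset of $\calS$, the relative equilibria form a compact subset of $\calC$. If they are finite in number for a given $m$, their indices as zeros of $\nabla V$ have sum $-2$.
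\end{lemma}

\begin{proof}
By \eqref{eq:grad}, $z$ is critical exactly when $m_ig_i=\kappa\lambda_i$ for some $\kappa$. Then $\kappa t=\sum m_ig_i\tau_i>0$, so $\kappa>0$. If $\lambda_i=0$, then $\tau_i=0$, so $P=\lambda_j\lambda_k=0$ and $z$ is a primary. This proves the first claim.

Locally uniformly in $m$, we have $\nabla V=-m_is_i^{-b}(z-p_i)+O(r_i)$ near $p_i$, and $\nabla V=z+o(\|z\|)$ at infinity. This gives compactness, and the index sum $1-3=-2$.
\end{proof}

\section{Eliminating the masses from the Hessian}

For $d\in\R^3$ put
\begin{equation}\label{eq:H}
H[d]=2\sum d_i(z-p_i)(z-p_i)^T-\Id,\qquad Q[d](\zeta)=2\zeta^TH[d]\,\zeta .
\end{equation}
These increase with each $d_i$. Since $(z-p_i)\times(z-p_j)=\pm\frac{\sqrt3}2\lambda_k$, we have
\begin{equation}\label{eq:det}
\tr H[d]=2\sum d_is_i-2,\qquad \det H[d]=1-2\sum d_is_i+3\sum_{i<j}d_id_j\lambda_k^2 .
\end{equation}
Unless other weights are indicated, $H$ and $Q$ refer to
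\[
d_i=\lambda_i/\rho_i>0 .
\]
Differentiating \eqref{eq:grad} shows that $D^2V=b\kappa H$ at a relative equilibrium. Its type therefore depends only on its position.

For a tangent vector $\zeta$ write $u_i=Ds_i(\zeta)=2(z-p_i)\cdot\zeta$ and $\xi_i=D\lambda_i(\zeta)$. The vector $u$ ranges over the plane $\sum\lambda_iu_i=0$. By \eqref{eq:bary}, $\xi_i=\frac13\sum u_j-u_i$, and $2\|\zeta\|^2=\sum\xi_i^2=-\sum\xi_iu_i$. Hence, for any weights,
\begin{equation}\label{eq:Q}
Q[d]=\sum d_iu_i^2-2\|\zeta\|^2=\sum(d_i-1)u_i^2+\tfrac13\Big(\sum u_i\Big)^2=\sum(d_i-q_i)u_i^2,
\end{equation}
where
\begin{equation}\label{eq:q}
q_i=\frac{2P-\lambda_i}{3\lambda_j\lambda_k}=1-\frac{(\lambda_i-\lambda_j)(\lambda_i-\lambda_k)}{3\lambda_j\lambda_k}.
\end{equation}
The last equality in \eqref{eq:Q} need only be checked on $u=(0,\lambda_3,-\lambda_2)$, where $2\|\zeta\|^2=\frac23s_1=\sum q_iu_i^2$, and on its two cyclic analogues. In particular,
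\begin{equation}\label{eq:nu}
Q=\sum\lambda_i\nu_iu_i^2,\qquad \nu_i=\frac{d_i-q_i}{\lambda_i}=\frac1{\rho_i}+\frac{\lambda_i-2P}{3\Pi}.
\end{equation}
Since $\lambda_i\,D\log M_i(\zeta)=\xi_i+d_iu_i$, the associated bilinear form is
\begin{equation}\label{eq:polar}
Q(\zeta,\zeta')=\sum\lambda_iu_i\,D\log M_i(\zeta').
\end{equation}
So $\zeta'$ is in the kernel of $Q$ exactly when the ratios $M_i/M_j$ are stationary along $\zeta'$.

We shall use the following properties of $g$, $\ell$ and $\rho$.
\begin{itemize}
\item[(F1)] We have $\rho'=(b+1)\ell-1=s^b(g-1)$. Thus $\rho$ is strictly concave, $\rho\le1-s$, and both $s+\rho$ and $\rho/(1-s)$ increase strictly on $(0,1)$.
\item[(F2)] For fixed $s$, $\ell$ decreases and $g$ increases with $b$. Also $\ell\le\log(1/s)\le g$, so $\rho\le1/e$.
\item[(F3)] We have $1/\ell=\frac b2+\frac b2\coth\big(\frac b2\log\frac1s\big)$. Since $\coth y>1/y$ and $\sinh y>y$ for $y>0$, it follows that on $\calC$
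\[
d_i>\frac{\lambda_i}{s_i}\Big(\frac1{\log(1/s_i)}+\frac b2\Big),\qquad \frac{\lambda_i}{\log(1/s_i)}\ge\frac{r_i\lambda_i}{\tau_i}.
\]
\item[(F4)] The function $1/\rho-1/(1-s)$ decreases on $(0,1)$. Indeed, it is minus the logarithmic derivative of the log-convex function $g(s)/(1-s)=\int_0^1(1-y+ys)^{-b-1}dy$.
\end{itemize}

\section{General strategy and key results}\label{sec:key}

The function $b/(1-3^{-b})$ increases from $1/\log3<1$ to infinity. Let $b_*\approx0.174$ be the point where it equals 1, and let $\alpha_*=2b_*-2\approx-1.652$.

\begin{theorem}\label{thm:main}
Let $\alpha>-2$.
\begin{itemize}
\item[(a)] If $\alpha\ne\alpha_*$, there are $\mu_c\in(0,1)$ and an increasing analytic function $\Lambda\colon(\mu_c,1]\to(1,\infty)$, tending to $1$ at $\mu_c$, such that the number of relative equilibria for $m\in\calM$ is
\[
\begin{cases}
10&\text{if } m_1/m_2>\mu_c \text{ and } m_3/m_2<\Lambda(m_1/m_2),\\
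9&\text{if } m_1/m_2>\mu_c \text{ and } m_3/m_2=\Lambda(m_1/m_2),\\
8&\text{otherwise.}
\end{cases}
\]
Exactly one of them is degenerate in the second case, and when $m_1:m_2:m_3=\mu_c:1:1$. For all other masses none is degenerate.
\item[(b)] If $\alpha=\alpha_*$, there are 7 relative equilibria for equal masses. For all other masses there are 8, all non-degenerate.
\end{itemize}
When there are ten, those in $\calT$ are three saddles and one extremum of $V$. The extremum is a minimum if $\alpha>\alpha_*$ and a maximum if $\alpha<\alpha_*$.
\end{theorem}

In case (a), the six symmetric copies of the closed graph of $\Lambda$ form a simple closed curve in $\calS$, which is the bifurcation set.

The proof rests on three results. The first disposes of the exterior of the triangle.

\begin{theorem}\label{thm:ext}
For every $m\in\calS$, each $\calA_i$ and each $\calB_i$ contains exactly one relative equilibrium. It is a non-degenerate saddle in $\calA_i$ and a non-degenerate minimum in $\calB_i$.
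\end{theorem}

Inside the triangle we order the coordinates rather than the masses, and work in the sector
\[
\Sigma=\{\lambda_1\ge\lambda_2\ge\lambda_3>0\},\qquad\text{where } s_1\le s_2\le s_3<t<1 .
\]
For $i<j$, let $J_{ij}$ be the mean value of $1/\rho(s)-1/(t-s)$ on $[s_i,s_j]$, or its value at $s_i$ if $s_i=s_j$. Then
\[
\log(M_j/M_i)=(s_j-s_i)J_{ij}.
\]
The integrand has the sign of the strictly decreasing function $t-s-\rho(s)$. At $s_i$ this is the sign of $d_i-1$. Define the relatively open sets
\[
Z_+=\{z\in\Sigma: J_{23}>0\},\qquad Z_-=\{z\in\Sigma:J_{12}<0\}.
\]
On $Z_+$ we have $J_{12}>0$ and $d_1,d_2>1$. On $Z_-$ we have $J_{23}<0$ and $d_2,d_3<1$. Let $h$ be the index of the heaviest mass: $h=3$ on $Z_+$ and $h=1$ on $Z_-$. Put
\[
\mu=M_{4-h}/M_2\le1,\qquad f=M_h/M_2\ge1 .
\]
On $Z_\pm$, two of the $M_i$ are equal only if the corresponding $\lambda_i$ are equal.

One point of $\Sigma$ plays a special role. On a median, two coordinates have a common value $x\in(0,\frac12)$. The corresponding $d_i$ equal
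\[
\frac1{3(1-x)}\cdot\frac{1-s}{\rho(s)},\qquad s=1-3x+3x^2 .
\]
By (F1) and (F2), this increases strictly with $x$, from $1/3$ to at least $e/2$. So it equals 1 at a single value $x_c$. At $x=\frac13$ it is $b/(1-3^{-b})$, so $\frac13-x_c$ has the sign of $b-b_*$. Let $z_c$ be the point of $\Sigma$ with two coordinates equal to $x_c$. There $d_2=1$, so $z_c\notin Z_+\cup Z_-$.

\begin{theorem}\label{thm:saddle}
We have $\det H<0$ on $\Sigma\setminus(Z_+\cup Z_-\cup\{z_c\})$.
\end{theorem}

The last result says that all bifurcations in $Z_\pm$ are quadratic and go the same way: two solutions disappear as the heaviest mass grows.

\begin{theorem}\label{thm:fold}
In $Z_\pm$, the level sets of $\mu$ are regular curves parametrized by $\pm s_h$. Along them the derivative of $f$ has the sign of $\det H$. At a point of $Z_\pm$ where $\det H=0$:
\begin{itemize}
\item[(a)] $\lambda_h\ne\lambda_2$, and the kernel of $Q$ is spanned by a vector with $u_h=1$ and $u_j<0$ for $j\ne h$;
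\item[(b)] $f$ has a non-degenerate local maximum along the level curve.
\end{itemize}
\end{theorem}

\section{Proofs of the key results}

\subsection{Proof of Theorem~\ref{thm:ext}}

We show that $H$ is indefinite on $\calA_1$ and positive definite on $\calB_1$. This suffices. Indeed, by \eqref{eq:polar} and Lemma~\ref{lem:basic}, the map $z\mapsto M/\sum M_i$ is then a proper local diffeomorphism from each of these connected sets to the simply connected set $\calS$. It is therefore a bijection.

\subsubsection{The region $\calA_1$}

Let $x=-\lambda_2$ and $y=-\lambda_3$. For $j=2,3$ we have $|\rho_j|\ge|\tau_j|>-P>x+y$. The vector $u=(0,y,-x)$ gives
\[
Q=d_2y^2+d_3x^2-\tfrac23(x^2+xy+y^2)<xy-\tfrac23(x^2+xy+y^2)<0 .
\]
It remains to find a positive direction. If $b\ge1$, then $s_1d_1=\lambda_1/\ell_1>1$, so $\tr H>0$.

If $b<1$, take $\zeta=z-p_1$. Then $u_1=2s_1$, and $u_j=s_j+s_1-1$ for $j=2,3$. By (F2), $|\rho_j|\le s_j(s_j-1)\le(1+r_1)^2u_j$. Hence
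\[
d_2u_2^2+d_3u_3^2\ge\frac{xu_2+yu_3}{(1+r_1)^2}=\frac{2\lambda_1s_1}{(1+r_1)^2}.
\]
Also $\lambda_1>1$, and $s_1d_1>r_1$ by (F3). So $Q/(2s_1)>2r_1+(1+r_1)^{-2}-1>0$.

\subsubsection{The region $\calB_1$}

Put $a=-\lambda_1$, $k=P/a$ and $n_i=(z-p_i)/r_i$. Let $\theta$ be the angle between $n_2$ and $n_3$. By \eqref{eq:bary},
\[
s_1-1=a(1-k),\qquad \lambda_2\lambda_3=a(1+a+k),\qquad \cot\theta=-\frac{1+2k}{\sqrt3}.
\]
Thus $k<1$. Also $\theta>\pi/3$, because $r_2,r_3<1$.

\textit{Case $P\le0$.} We compare with the weights $d_i^0=\lambda_i/\tau_i=1-P/\tau_i$. From \eqref{eq:sym},
\[
\sum d_i^0s_i=2-\frac{3P^2(1+P)}{\tau_1\tau_2\tau_3},\qquad \sum_{i<j}d_i^0d_j^0\lambda_k^2=\frac{\Pi t}{\tau_1\tau_2\tau_3}.
\]
So \eqref{eq:det} gives $\det H[d^0]=3P(P^2-\Pi)/(\tau_1\tau_2\tau_3)$. If $P<0$, this is positive, and $Q[d^0]>0$ on the line $u_1=0$ by \eqref{eq:Q}. If $P=0$, then $Q[d^0]=\frac13(\sum u_i)^2$. In both cases $H[d^0]\ge0$.

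Let $\eta=d_1/d_1^0=\tau_1/\rho_1\in(0,1)$. For $j=2,3$, (F3) and $r_1\le1+r_j$ give
\[
\frac1{\ell_j}+\eta>\Big(\frac{r_j}{\tau_j}+\frac b2\Big)+\Big(\frac1{r_1}-\frac b2\Big)\ge\frac1{\tau_j}.
\]
As $d_j^0\ge1$, it follows that $s_j(d_j-\eta d_j^0)=d_j^0\big(\tau_j(1/\ell_j+\eta)-\eta\big)>1-\eta$. Therefore
\[
H>\eta H[d^0]+(1-\eta)\big(2n_2n_2^T+2n_3n_3^T-\Id\big).
\]
The last matrix has eigenvalues $1\pm2\cos\theta$. They are non-negative, since $\pi/3<\theta\le2\pi/3$.

\textit{Case $P>0$.} Now $0<k<1$ and $\theta>2\pi/3$. Put
\[
\hat d_i(\beta)=\frac{\lambda_i}{s_i}\Big(\frac1{\log(1/s_i)}+\frac\beta2\Big),\qquad \beta_1=\frac2{\log s_1},
\]
so that $\hat d_1(\beta_1)=0$. By (F3), $d_i>\hat d_i(\min(b,\beta_1))$ for all $i$. Since $H[\hat d(\beta)]$ is affine in $\beta$, it suffices to prove that it is positive semidefinite at $\beta=\beta_1$ and at $\beta=0$.

At $\beta_1$ we have $H[\hat d]+\Id=w_2n_2n_2^T+w_3n_3n_3^T$ with $w_j>2\lambda_j/(s_1-1)$. The smaller eigenvalue of this matrix is at least its determinant divided by its trace, which is $\sin^2\theta/(1/w_2+1/w_3)$. This exceeds 1, because
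\[
\frac1{w_2}+\frac1{w_3}<\frac{(1-k)(1+a)}{2(1+a+k)}<\frac{1-k}2<\frac3{4(1+k+k^2)}=\sin^2\theta .
\]

At $\beta=0$, (F3) gives $\hat d_i\ge\lambda_i/(r_i\tau_i)$. By symmetry assume $\lambda_2\ge\lambda_3$. Let $X=1-s_2-s_3=-2r_2r_3\cos\theta>r_2r_3$. For $\gamma>0$ consider the weights
\[
d^\gamma=\Big(\frac{\gamma a}{s_1+s_2-1},\ \frac{1-\gamma\lambda_2}{2s_2},\ \frac{\gamma\lambda_3}X\Big).
\]
Then $H[d^\gamma](z-p_2)=-\gamma\sum\lambda_i(z-p_i)=0$. The eigenvalue in the orthogonal direction has the form $\gamma/\gamma_0-1$ with $\gamma_0>0$. So $H[d^\gamma]\ge0$ for $\gamma\ge\gamma_0$. Moreover $H[d^{\gamma_0}]=0$, so $d^{\gamma_0}=q$ by \eqref{eq:Q}.

Let $\gamma_1=1/(1+r_2)$. We have $\hat d_i\ge d_i^{\gamma_1}$ for each $i$:
\begin{itemize}
\item for $i=1$, because $r_1\le1+r_2$;
\item for $i=2$, because $2s_2\hat d_2+\gamma_1\lambda_2\ge\lambda_2/(1-r_2)$ and $s_2=(1-\lambda_2)^2+a\lambda_3\ge(1-\lambda_2)^2$;
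\item for $i=3$, because $(1+r_2)X\ge r_3X+r_3s_2=r_3\tau_3$.
\end{itemize}
This finishes the proof if $\gamma_1\ge\gamma_0$.

If $\gamma_1<\gamma_0$, then $\hat d_2\ge d_2^{\gamma_1}>q_2$, and it remains to show $\hat d_1\ge q_1$ and $\hat d_3\ge q_3$. First,
\[
q_1=\frac{1+2k}{3(1+a+k)}<\frac12<\frac1{r_1(1-k)}\le\hat d_1 .
\]
Next let $x=\lambda_3/\lambda_2\le1$. The condition $P>0$ reads $\lambda_3>a(1+x)$, so \eqref{eq:q} gives $q_3\le(1+x+x^2)/3$. If $x\le\frac35$, then $q_3<\frac23<\lambda_3/\tau_3\le\hat d_3$, because $\lambda_3-2P=s_1+s_2-1>0$. If $x>\frac35$, then $\lambda_3=(1+a)x/(1+x)>\frac38$, and $\hat d_3\ge e\lambda_3>1\ge q_3$. \qed

\subsection{Proof of Theorem~\ref{thm:saddle}}

On $\Sigma$ we have $P^2\ge3\Pi\ge\lambda_2\lambda_3$. By \eqref{eq:bary} and \eqref{eq:sym}, this gives
\begin{equation}\label{eq:tau}
\tau_2\tau_3\ge\big(P+\sqrt{\lambda_2\lambda_3}\big)^2\ge4\lambda_2\lambda_3,\qquad \tau_1\tau_2\tau_3\ge7\Pi .
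\end{equation}
The next two lemmas provide a negative and a positive direction of $Q$ at the points in question, and so prove the theorem.

\begin{lemma}\label{lem:neg}
If $z\in\Sigma\setminus(Z_+\cup\{z_c\})$, then $Q$ is negative on the line $u_1=0$.
\end{lemma}

\begin{proof}
Let $x=\lambda_3/\lambda_2$ and $u=(0,x,-1)$. Then $Q=x^2d_2+d_3-\frac23(1+x+x^2)$. If $x=1$, the hypothesis says that $d_2=d_3<1$, so $Q<0$.

Let $x<1$. Since $M_3\le M_2$, we have $s_3-s_2=M_2g_2-M_3g_3\ge M_2(g_2-g_3)$. The inverse of $g$ is $\sigma(y)=(1+by)^{-1/b}$. The function $|\sigma'|$ is convex, and $|\sigma'(g_j)|=M_j/d_j$. So the trapezoidal rule gives
\[
M_2\le\frac{s_3-s_2}{g_2-g_3}\le\frac12\Big(\frac{M_2}{d_2}+\frac{M_3}{d_3}\Big),\qquad\text{whence}\qquad\frac1{d_2}+\frac1{d_3}\ge2 .
\]
Put $R=\rho_3/\rho_2=xd_2/d_3$ and $\psi(y)=y+1/y-2$. Then
\[
Q\le\frac12\Big(\frac1{d_2}+\frac1{d_3}\Big)(x^2d_2+d_3)-\frac23(1+x+x^2)=\frac x6\big(3\psi(R)-\psi(x)\big).
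\]
If $R\le1$, then $R\ge\tau_3/\tau_2$ by (F1). So \eqref{eq:tau} gives $\psi(R)\le(\lambda_2-\lambda_3)^2/(\tau_2\tau_3)\le\psi(x)/4$, and $Q<0$.

Suppose $R>1$. We have $s_2\ge(\lambda_1+\lambda_3/2)^2\ge\frac14$. Let $w=2^{-b}$. The logarithmic mean is at most the arithmetic mean, so $(1-w)/b\le\frac12(1+w)\log2$. Hence, for $s\ge\frac14$,
\[
\rho'(s)\le\rho'(\tfrac14)=\frac{1-w^2}b-w^2\le\frac7{20}(1+w)^2-w^2\le\frac7{13}.
\]
Together with $J_{23}\le0$, this gives $\log R\le\frac7{13}\int_{s_2}^{s_3}ds/\rho\le\frac7{13}\log(1/x)$. As $\psi(e^y)=4\sinh^2(y/2)$, we get $\psi(R)\le\frac{49}{169}\psi(x)<\psi(x)/3$.
\end{proof}

\begin{lemma}\label{lem:pos}
If $Q\le0$ at a point $z\in\Sigma\setminus\{z_c\}$, then $z\in Z_-$, $b<1$ and $\lambda_3>\frac14$.
\end{lemma}

\begin{proof}
Since $\tr H=2\sum\lambda_i/\ell_i-2>2b-2$, we have $b<1$.

We first show that $x=\lambda_1$ is less than $0.44$. Take $\zeta=z-p_1$, so that $u_1=2s_1$ and $\lambda_2u_2+\lambda_3u_3=-2xs_1$. By the Cauchy--Schwarz inequality, $Q(\zeta)\le0$ implies
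\begin{equation}\label{eq:radial}
2s_1d_1+\frac{2x^2s_1}W\le1,\qquad W=\lambda_2\rho_2+\lambda_3\rho_3 .
\end{equation}
We have $s_1\ge\frac34(1-x)^2$, and so $2s_1d_1\ge x/\log(1/r_1)\ge exr_1\ge2.35\,x(1-x)$.

Since $W\le(1-x)/e$, the left side of \eqref{eq:radial} is at least $x(1-x)(2.35+4x)$. This function is concave on $[0.44,0.6]$ and exceeds 1 at both ends. Since also $W\le\lambda_2\tau_2+\lambda_3\tau_3=(1+x)s_1$, inequality \eqref{eq:radial} implies $2.35\,x(1+x)\le1+2x$. This fails for $x\ge0.6$. Hence $\lambda_1<0.44$.

Next, for any $\zeta$, the relations $\sum\xi_i^2=-\sum\xi_iu_i$ and $\sum d_iu_i^2\le\sum\xi_i^2$ give, by Cauchy--Schwarz,
\begin{equation}\label{eq:dual}
\sum\Big(1-\frac1{d_i}\Big)\xi_i^2\le0\qquad\text{whenever }\sum\xi_i=0 .
\end{equation}
Take $\xi=(1,-1,0)$ and recall that $d_i\ge e\lambda_i$. We get $\lambda_2\le1/e$. So $\lambda_3>0.56-1/e>1/(2e)$, and $d_3>\frac12$.

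If $\lambda_1=\lambda_2$, the same $\xi$ gives $d_1=d_2\le1$. As $z\ne z_c$, we have $z\in Z_-$.

Suppose that $\lambda_1>\lambda_2$ and $J_{12}\ge0$. Then $d_1>1$ and $M_2\ge M_1\ge(s_2-s_1)/(g_1-g_2)$. Write $s_2/s_1=e^{2y}$. Since $d_i=M_is_i^{-b-1}$ and $b<1$,
\[
\sqrt{d_1d_2}\ge\frac{s_2-s_1}{g_1-g_2}\,(s_1s_2)^{-(b+1)/2}=\frac{b\sinh y}{\sinh by}\ge1 .
\]
For $\xi=(d_1,-1,1-d_1)$, the sum in \eqref{eq:dual} then exceeds $d_1(d_1-1)+(1-d_1)-(d_1-1)^2=0$. This contradiction shows that $z\in Z_-$ in all cases.

Finally, $J_{12}<0$ and $1/\rho\ge e$ show that the logarithmic mean of $\lambda_1,\lambda_2$ is at most $1/e$. Hence $\lambda_1\lambda_2\le e^{-2}<0.136$. If $\lambda_3\le\frac14$, then $\frac38\le\lambda_1<0.44$ and $\lambda_1\lambda_2\ge\lambda_1(\frac34-\lambda_1)>0.44\cdot0.31>0.136$. So $\lambda_3>\frac14$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fold}}

\subsubsection{Reduction to one variable}

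Let $\zeta_0$ span the line $u_h=0$. We have $Q(\zeta_0)>0$ on $Z_+$ by \eqref{eq:Q}, and $Q(\zeta_0)<0$ on $Z_-$ by Lemma~\ref{lem:neg}. Formula \eqref{eq:polar} reads
\begin{equation}\label{eq:polar2}
Q(\zeta,\cdot)=\lambda_{4-h}u_{4-h}\,D\log\mu+\lambda_hu_h\,D\log f .
\end{equation}
Hence $D\mu(\zeta_0)\ne0$, and $(\mu,s_h)$ are local coordinates. Let $\zeta$ be the tangent to the level curve of $\mu$ with $u_h=1$. Then $Q(\zeta_0,\zeta)=0$ and $Q(\zeta)=\lambda_hD\log f(\zeta)$. So $\pm Df(\zeta)$ has the sign of $\det H$, as claimed.

From now on assume $\det H=0$. Then $\zeta$ spans the kernel, and $\pm Q\ge0$. The three numbers $D\log M_i(\zeta)=\xi_i/\lambda_i+u_i/\rho_i$ have a common value $k$, and $k=\sum d_iu_i$. Put $N=2\|\zeta\|^2=\sum d_iu_i^2$.

Since $Q(\zeta,\cdot)=0$, the sum $\sum\lambda_iu_i(\log M_i)''$ is the same along all curves with velocity $\zeta$. Along the level curve it is $\lambda_h(\log f)''$. Along the straight line,
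\[
(\log M_i)''=-\Big(k-\frac{u_i}{\rho_i}\Big)^2-\frac{\rho'(s_i)u_i^2}{\rho_i^2}+\frac N{\rho_i}.
\]
Using $\sum\lambda_iu_i=0$ and $1+\rho'=(b+1)\rho/s$, we obtain
\[
\lambda_h(\log f)''=-\sum\lambda_iu_iF_i,\qquad F_i=\frac{(b+1)u_i^2}{s_i\rho_i}-\frac{3N}{\rho_i}.
\]
Thus (b) follows from (a) and the inequalities
\begin{equation}\label{eq:goal}
F_h>F_j\qquad(j\ne h).
\end{equation}

We need two more facts. First, (F4) and \eqref{eq:tau} show that everywhere on $\Sigma$
\begin{equation}\label{eq:nu23}
\nu_2-\nu_3\ge(\lambda_2-\lambda_3)\Big(\frac1{3\Pi}-\frac1{\tau_2\tau_3}\Big)\ge0,\qquad\text{with }\nu_2>\nu_3\text{ if }\lambda_2>\lambda_3 .
\end{equation}
Second, by \eqref{eq:nu} the product $\nu_iu_i$ does not depend on $i$. At least two of the $u_i$ are non-zero. So, unless two of the $\nu_i$ vanish, none of them does and $u_i=\nu_h/\nu_i$. In that case the $\nu_i$ are not all of one sign.

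\subsubsection{The set $Z_+$}

Here $d_1,d_2>1$. If $\lambda_2=\lambda_3$, then $Q$ would be definite by \eqref{eq:Q}. So $\lambda_2>\lambda_3$ and $\nu_2>\nu_3$. Also $\nu_1>0$, as $q_1\le1$. Since $Q\ge0$, the numbers $\nu_2,\nu_3$ are not both negative. Hence $\nu_1,\nu_2>0>\nu_3$, which proves (a).

\textit{Step 1: bounds for $b<1$.} In this case $\rho\ge s(1-s)$, so $J_{23}>0$ gives $\lambda_2s_2/\tau_2\le\lambda_3s_3/\tau_3$. Since $\lambda_is_i/\tau_i=1+P-\tau_i-P/\tau_i$, this means $\tau_2\tau_3\ge P$, or $s_3\le\lambda_2/\tau_2$. Moreover $P/\lambda_2\ge\lambda_1+2\lambda_3\ge(1+3\lambda_3)/2$. This gives the first of the bounds
\begin{equation}\label{eq:smallb}
s_3\le\frac2{3(1+\lambda_3)},\qquad s_1>\frac1{25}\qquad(b<1).
\end{equation}
For the second, $(1+3\lambda_1)/4\le\lambda_1+\lambda_2/2\le r_3<0.82$. So $\lambda_1<0.76$ and $s_1>\frac34(0.24)^2$.

\textit{Step 2: the numbers $\omega_i=|u_i|/s_i$ satisfy $\omega_1\le\omega_2\le\omega_3$.} We have $\lambda_2|u_2|<\lambda_3u_3$ and $\lambda_2s_2-\lambda_3s_3=(\lambda_2-\lambda_3)(\lambda_1-P)\ge0$. So $\omega_2\le\omega_3$.

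The inequality $\omega_1\le\omega_2$ means $s_1\nu_1\ge s_2\nu_2$. By \eqref{eq:bary} and \eqref{eq:nu},
\[
s_1\nu_1-s_2\nu_2=\frac{(\lambda_1-\lambda_2)\tau_3}{3\Pi}-\Big(\frac1{\ell_2}-\frac1{\ell_1}\Big).
\]
With $s=e^{-2y}$, we have $(1-s)^2(1/\ell)'=(b\sinh y/\sinh by)^2$. This is at most 1 if $b\ge1$. If $b<1$ and $s>\frac1{25}$, it is at most $(\sinh y/y)^2<(2.4/\log5)^2<\frac94$. So
\[
\frac1{\ell_2}-\frac1{\ell_1}\le\frac94\,\frac{\lambda_1-\lambda_2}{\tau_1\tau_2},
\]
and the claim follows from \eqref{eq:tau}, as $\frac73>\frac94$.

\textit{Step 3: proof of \eqref{eq:goal}.} By Step 2, $N=\sum\lambda_i|u_i|\omega_i/\ell_i\le2\lambda_3/(s_3\ell_3)$. The quotient $(1/\rho)'/(1/\ell)'$ equals $(1-g)/s$, whose derivative $(b+1)g/s^2$ is positive on $(0,1)$. Since $F_i=(b+1)\omega_i^2/\ell_i-3N/\rho_i$, we get for $j=1,2$
\[
F_3-F_j\ge\Big(\frac1{\ell_3}-\frac1{\ell_j}\Big)\Big(\frac{b+1}{s_3^2}-\frac{3N(1-g_3)}{s_3}\Big).
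\]
This is positive if $g_3\ge1$. If $g_3<1$, it suffices to show $(b+1)\ell_3>6\lambda_3(1-g_3)$. By (F1), this is
\begin{equation}\label{eq:last}
(1-g_3)(s_3^b+6\lambda_3)<1 .
\end{equation}
Let $b\ge1$. Then $s_3^b\le s_3$ and $1-g_3\le2-1/s_3\le s_3<1-\lambda_3$. Also $\lambda_1\lambda_2\ge\lambda_3(1-2\lambda_3)$, so $\tau_3\ge3\lambda_3(1-\lambda_3)$. The left side of \eqref{eq:last} is therefore less than $1-2\tau_3+6\lambda_3(1-\lambda_3)\le1$.

Let $b<1$. By (F2) and \eqref{eq:smallb}, $1-g_3\le1+\log\frac23-\log(1+\lambda_3)<\frac35-\frac67\lambda_3$, as $\lambda_3\le\frac13$. The left side of \eqref{eq:last} is therefore less than $\frac17(4.2-6\lambda_3)(1+6\lambda_3)\le\frac17(2.6)^2<1$.

\subsubsection{The set $Z_-$}

Here $Q\le0$, so $b<1$ and $\lambda_3>\frac14$ by Lemma~\ref{lem:pos}. Since $d_2<1\le q_2$, \eqref{eq:nu23} gives $\nu_3\le\nu_2<0$. Hence $\nu_1>0$ and $\lambda_1>\lambda_2$. This proves (a), and shows that $|u_3|\le|u_2|$.

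We claim that $|u_2|<1$. By \eqref{eq:nu}, the $\nu_i$ are the values at $\lambda_i$ of the convex function $\lambda\mapsto1/\rho(t-\lambda)+(\lambda-2P)/(3\Pi)$. Comparing slopes and dividing by $\nu_1$, we get
\[
\frac{1+1/|u_3|}{\lambda_1-\lambda_3}\le\frac{1+1/|u_2|}{\lambda_1-\lambda_2}.
\]
If $|u_2|\ge1$, this gives $|u_3|\ge(\lambda_1-\lambda_2)/(1-3\lambda_3)>(\lambda_1-\lambda_2)/\lambda_3$. That contradicts $\lambda_2|u_2|+\lambda_3|u_3|=\lambda_1$, and the claim follows.

Thus $N\le\sum u_i^2<3$. Let $\Phi(s)=(b+1)/(s\rho)-3N/\rho$. Then $F_1=\Phi(s_1)$, and $F_j<\Phi(s_j)$ for $j=2,3$. So it suffices to show that $\Phi$ decreases on $(0,s_3]$. We have
\[
-s^{1-b}\rho^2\,\Phi'=(b+1)(2g-1)-3Ns(g-1).
\]
Since $s_3<(1-\lambda_3)^2<\frac9{16}$, we have $g>\log\frac{16}9>\frac12$. So the right side is positive where $g\le1$. Where $g>1$, we use $s\le1/(1+g)$, which holds by (F2) since $b<1$. The right side then exceeds
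\[
2g-1-\frac{9(g-1)}{1+g}=\frac{2(g-2)^2}{1+g}\ge0 .
\]
This proves \eqref{eq:goal}, and with it Theorem~\ref{thm:fold}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{The level curves of $\mu$}

Let $Z$ be $Z_+$ or $Z_-$, and let $I=Z\cap\{\lambda_h=\lambda_2\}=Z\cap\{f=1\}$. Let $O$ be the centroid. By Section~\ref{sec:key}, $I$ is the half-open segment $[O,z_c)$ if $Z=Z_+$ and $b>b_*$, or if $Z=Z_-$ and $b<b_*$. Otherwise $I$ is empty.

By Theorem~\ref{thm:fold}(a), $Q$ is non-degenerate on $I$. As $f$ is constant there, $\mu$ has non-zero derivative along $I$. So, if $I\ne\emptyset$, then $\mu$ decreases along $I$ from 1 to a value $\mu_c=\mu(z_c)\in(0,1)$.

Next we look at the boundary of the triangle. As $z\to p_1$ in $\Sigma$, we have $M_1\to0$, while $M_2\sim\lambda_2/\tau_2\ge\frac13$. At the other points of $\overline\Sigma$ with $\lambda_3=0$, we have $M_3/M_2\to0$. Since $f\ge1$ on $Z$, any subset of $Z$ on which $\mu$ is bounded away from zero has compact closure in $\Sigma$.

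Let $\Gamma$ be a component of a level set of $\mu$ in $Z\setminus I$. If $\mu=1$, it lies in the side $\lambda_{4-h}=\lambda_2$ of $\Sigma$. Otherwise it lies in the interior of $\Sigma$. In both cases it is an open arc parametrized by $\pm s_h$. A limit point of either end lies in $I$ or in the relative boundary of $Z$, and $f=1$ there.

On $\Gamma$ we have $f>1$, and every critical point of $f$ is a non-degenerate maximum. So there is exactly one, with $\det H>0$ before it and $\det H<0$ after it. A limit point of the initial end thus has $\det H\ge0$. By Theorem~\ref{thm:saddle}, it lies in $I\cup\{z_c\}$.

Hence every value of $\mu$ on $Z$ is attained on $I\cup\{z_c\}$. If $I$ is empty, then $\mu$ is constant on $Z$. As $D\mu\ne0$, this forces $Z=\emptyset$.

If $I$ is not empty, then $\mu\ge\mu_c$ on $Z$. Equality would give a local minimum of $\mu$ in the interior of $\Sigma$, so $\mu>\mu_c$. Thus $\Gamma$ starts at the unique point of $I$ with the same value of $\mu$. Conversely, exactly one such arc starts at each point of $I$, because the level curves are transversal to $I$. We have proved:

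\begin{quote}
If $b=b_*$, both $Z_+$ and $Z_-$ are empty. Otherwise exactly one is non-empty, namely $Z=Z_+$ for $b>b_*$ and $Z=Z_-$ for $b<b_*$. On $Z$, $\mu$ takes the values in $(\mu_c,1]$, and each level set is a single half-open arc. Along it $f$ increases from 1 to a maximum $\Lambda(\mu)$, with $\det H>0$, and then decreases, with $\det H<0$.
\end{quote}

The maximum is non-degenerate, so $\Lambda$ is analytic. By \eqref{eq:polar2} and Theorem~\ref{thm:fold}(a),
\[
\frac{d\log\Lambda}{d\log\mu}=-\frac{\lambda_{4-h}u_{4-h}}{\lambda_h}>0 .
\]
As $\mu\to\mu_c$, any limit of the maximum points is degenerate and lies outside $Z$. So it is $z_c$, and $\Lambda\to1$.

Finally, we describe $H$ at $z_c$. By symmetry, the directions along and across the median are eigendirections. Across the median $Q=0$, by \eqref{eq:Q}. If $b\ne b_*$, then $H\ne0$: either $\lambda_1>\lambda_2$ and $d_1>1\ge q_1$, or $\lambda_2>\lambda_3$ and $\nu_2>\nu_3$. Since $f=1$ on the median, $\mu$ then has non-zero derivative along the median at $z_c$.

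\subsubsection{Counting the solutions}

By Theorem~\ref{thm:ext}, six relative equilibria lie outside $\calT$, and their indices have sum zero. So the index sum in $\calT$ is $-2$.

Call a relative equilibrium in $\calT$ \emph{special} if it is not a non-degenerate saddle. Let $m\in\calM$. By Theorem~\ref{thm:saddle}, sorting the coordinates of a special equilibrium gives a point $z_0\in Z_+\cup Z_-\cup\{z_c\}$ with $\det H\ge0$. If $b=b_*$, this point is $O$ and the masses are equal. Otherwise $(\mu,f)=(m_1/m_2,m_3/m_2)$ at $z_0$, and these conditions determine $z_0$. Conversely, any such $z_0$ gives a special equilibrium after a permutation.

At $z_0$, equal masses correspond to equal coordinates. So a permutation that preserves the masses fixes the equilibrium. Thus \emph{there is at most one special equilibrium}, and the following cases remain.

\begin{enumerate}
\item \textit{There is none.} Then $\calT$ contains exactly two saddles, and the total is 8.

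\item \textit{$b\ne b_*$, $m_1/m_2>\mu_c$ and $m_3/m_2<\Lambda(m_1/m_2)$.} The special equilibrium is a non-degenerate extremum. By the sign of $Q(\zeta_0)$, it is a minimum for $b>b_*$ and a maximum for $b<b_*$. There are three saddles in $\calT$, and the total is 10.

\item \textit{$b\ne b_*$, $m_1/m_2>\mu_c$ and $m_3/m_2=\Lambda(m_1/m_2)$.} A small increase of $m_3/m_2$ leads to case 1. Non-degenerate saddles persist, so there are at most two in $\calT$. The special equilibrium disappears under this change, so its index is zero. Hence there are exactly two saddles in $\calT$, and the total is 9.

\item \textit{$b\ne b_*$ and $m_1:m_2:m_3=\mu_c:1:1$.} Up to a permutation, the special equilibrium is $z_c$. A small decrease of $m_1/m_2$ leads to case 1, with one of the two solutions on the median near $z_c$. So there is at most one saddle in $\calT$. On the other hand, $\mu$ tends to zero at both ends of the median, and crosses the value $\mu_c$ at $z_c$. It therefore takes this value a second time. The total is 8.

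\item \textit{$b=b_*$ and the masses are equal.} The special equilibrium is $O$. Nearby masses belong to case 1, so there are at most two saddles in $\calT$. By rotational symmetry their number is divisible by three. So there are none, and the total is 7. \qed
\end{enumerate}

\textbf{Remark:} For $\alpha=1$ one finds $x_c\approx0.2150$ and $\mu_c\approx0.2717$. This gives $m\approx(0.1196,0.4402,0.4402)$, the mass of the cubic bifurcation in \cite{BL14,FTZ}. These values are not used in the proof.

\section{Conclusions and future work}

We have counted the relative equilibria for all positive masses and all $\alpha>-2$. The count of \cite{BL14,FTZ} is the case $\alpha=1$. The description does not continue below $-2$. For $b<0$ we have $M_1>|b|$ on $\calA_1$, while $M_2$ is bounded there. So $\calA_1$ contains no relative equilibrium when $m_1/m_2$ is small.

We have not settled the unrestricted 4-body problem, where the expected maximum is 50. By \cite{Tomar}, only the concave configurations remain to be counted. It would suffice to show that, up to similarity, there are at most four for each choice of the interior body. Theorem~\ref{thm:main} gives this bound when that body is weightless. For a positive mass the outer triangle is in general not equilateral, and we do not have substitutes for Theorems~\ref{thm:saddle} and~\ref{thm:fold}.

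\appendix

\section{Three primaries at rest}\label{app}

Without the centrifugal term, the triangle may be arbitrary. The problem is then Maxwell's, for three positive point charges, and the conjectured bound is 4. For non-degenerate equilibria, the bound 12 was proved in \cite{GNS} and lowered to 6 in \cite{GNNS}. Charges of equal magnitude were treated in \cite{Tsai}. For five charges, Maxwell's bound is false \cite{ABK}.

\begin{theorem}
Let $p_1,p_2,p_3\in\R^2$ be non-collinear, let $m_i>0$, and let $\alpha>0$. Then $U=\frac1\alpha\sum m_ir_i^{-\alpha}$ has at most four critical points.
\end{theorem}

\begin{proof}
Put $a_i=m_is_i^{-b}$ and $\kappa=\sum a_i$. Then
\[
\nabla U=-\sum a_i(z-p_i),\qquad D^2U=K-\kappa\,\Id,\qquad K=2b\sum\frac{a_i}{s_i}(z-p_i)(z-p_i)^T .
\]
Since $\tr D^2U=2(b-1)\kappa>0$, every critical point is a non-degenerate saddle or has $D^2U\ge0$. We claim that at most one is of the second kind.

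Suppose that $z\ne z'$ both are. We use primes for quantities at $z'$, and put $\delta=\|z-z'\|^2$. The critical equations give
\begin{equation}\label{eq:A1}
\sum a_i(s_i'-s_i)=\kappa\delta,\qquad \sum a_i'(s_i-s_i')=\kappa'\delta .
\end{equation}
Let $\zeta=\kappa'K^{-1}(z-z')$ and $y_i=2ba_is_i^{-1}(z-p_i)\cdot\zeta$. Then $\sum y_i(z-p_i)=\kappa'(z-z')=\sum a_i'(z-p_i)$, so $y=a'-\gamma a$ for some $\gamma$. Since $\sum y_is_i=0$, we have $\gamma=\sum a_i's_i/\sum a_is_i$. As $K\ge\kappa\,\Id$,
\begin{equation}\label{eq:A2}
\sum\frac{s_i}{ba_i}(a_i'-\gamma a_i)^2=2\kappa'(z-z')\cdot\zeta\le\frac{2\kappa'^2\delta}\kappa .
\end{equation}
The same holds with the two points exchanged and $\gamma'=\sum a_is_i'/\sum a_i's_i'$. By \eqref{eq:A1}, $\gamma\gamma'>1$.

Write $s_i'/s_i=e^{2x_i}$, and define
\[
w_i=\frac{s_i'-s_i}{a_i-a_i'}=\sqrt{\frac{s_is_i'}{a_ia_i'}}\,\frac{\sinh x_i}{\sinh bx_i}\le\frac1b\sqrt{\frac{s_is_i'}{a_ia_i'}},
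\]
extended by continuity to $x_i=0$. Give $\R^3$ the inner product with the positive weights $w_i$, and put $L(v)=\langle a'-\gamma a,\ va'-a\rangle$. By Cauchy--Schwarz and the two versions of \eqref{eq:A2},
\[
L(\gamma')\le2\delta\sqrt{\kappa\kappa'} .
\]

The affine function $L$ is strictly increasing. To see this, let $R_i=a_i'/a_i$; these are not all equal, since $z\ne z'$. The numbers $\gamma$ and $\langle a',a'\rangle/\langle a,a'\rangle$ are averages of the $R_i$, with weights $a_is_i$ and $w_ia_ia_i'$ respectively. The second weight divided by the first is $(R_i^{-1/b}-1)/(R_i^{-1}-1)$, which increases strictly with $R_i$ because $b>1$. So the second average is larger, and the slope $\langle a'-\gamma a,a'\rangle$ is positive.

By \eqref{eq:A1}, $\langle a,a-a'\rangle=\kappa\delta$ and $\langle a',a'-a\rangle=\kappa'\delta$. Therefore
\[
L(\gamma')>L(1/\gamma)=\gamma\kappa\delta+\frac{\kappa'\delta}\gamma+\Big(\gamma+\frac1\gamma-2\Big)\langle a,a'\rangle\ge2\delta\sqrt{\kappa\kappa'} .
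\]
This contradiction proves the claim.

The vectors $\partial(\nabla U)/\partial m_i$ span $\R^2$, so by Sard's theorem $U$ is a Morse function for almost all masses. Its index sum is $-2$, as in Lemma~\ref{lem:basic}. With no maximum and at most one minimum, it then has at most three saddles. Non-degenerate saddles persist under perturbation, so there are at most three for all masses. By the claim there is at most one other critical point.
\end{proof}

\end{document}
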